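\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\usepackage[left=2.7cm,right=2.7cm,top=3cm,bottom=3cm]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\HS}{{\mathbb R}^N_+}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[A Liouville theorem in half-spaces]{A Liouville theorem in half-spaces for unbounded solutions of quasilinear degenerate elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{\it 2020 Mathematics Subject Classification: 35B53, 35B45, 35J92, 35J70}

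\begin{document}

\begin{abstract}
We prove universal gradient and energy estimates for positive solutions of $-\Delta_p u=u^q$, provided that $q$ does not lie between the Serrin exponent and the Sobolev exponent of any dimension $k\le N$. For $p\ge2$ we deduce that the Dirichlet problem in a half-space has no positive solution. The solution is not assumed to be bounded, monotone or stable, and its growth is arbitrary. The result holds in every dimension and covers all the exponents $q$ above an explicit threshold that depends only on $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

We study the Lane--Emden problem
\begin{equation}\label{P}
\begin{cases}
-\Delta_p u=-\dv(|\nabla u|^{p-2}\nabla u)=u^q & \text{in }\HS,\\
u\ge0 & \text{in }\HS,\\
u=0 & \text{on }\partial\HS,
\end{cases}
\end{equation}
where $1<p<N$ and $q>p-1$. Points of $\HS$ are written $x=(x',y)$, with $x'\in\R^{N-1}$ and $y=x_N>0$. A solution is a weak solution of class $C^1(\overline{\HS})$; every weak solution that is locally bounded up to the boundary has this regularity \cite{Di,To}. We ask whether $u$ must vanish when nothing is known about its behaviour at infinity.

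For $p=2$, Gidas and Spruck \cite{GS} gave a positive answer up to the Sobolev exponent. Larger exponents have been reached under additional hypotheses. Bounded solutions were studied by Dancer \cite{Da} and Farina \cite{Fa}, and excluded for all $q>1$ by Chen, Lin and Zou \cite{CLZ}. Dupaigne, Sirakov and Souplet \cite{DSS} treated monotone solutions, and hence solutions bounded on strips. Dupaigne, Farina and Petitt \cite{DFP} treated solutions that are stable outside a compact set. See also \cite{SV}, and \cite{LS} for a recent account.

For $p\ne2$, subcritical exponents are covered by the work of Serrin and Zou \cite{SZ} and of Zou \cite{Z}. Supercritical exponents with $2<p<3$ were considered by Farina, Montoro and Sciunzi \cite{FMS1}. They proved that positive solutions with $|\nabla u|\in L^\infty(\HS)$ are monotone in $y$. They deduced that no such solution exists if $q$ is below the exponent $q_c(N,p)$ of Joseph--Lundgren type introduced in \cite{DFSV}, or below $q_c(N-1,p)$ if $u$ is also bounded. The condition $p<3$ was removed in \cite{FMS2}, and the case $1<p<2$ is studied in \cite{FMRS}. In these three papers the gradient bound is what allows the moving plane method to start. In the supercritical range it cannot be recovered by the usual blow-up argument, because the equation has entire solutions.

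Here we remove the gradient bound, together with the restriction $q<q_c$, for an explicit set of exponents that contains all large $q$. For an integer $k>p$ let
\[
q_{\rm Se}(k)=\frac{k(p-1)}{k-p},\qquad q_{\rm So}(k)=\frac{kp}{k-p}-1
\]
be the Serrin exponent and the Sobolev exponent in dimension $k$. Our assumption is the following:
\begin{itemize}
\item[$(H)$] $q\notin[q_{\rm Se}(k),q_{\rm So}(k)]$ for every integer $k$ with $p<k\le N$.
\end{itemize}
Equivalently, no integer $k\le N$ belongs to the interval $[d_-,d_+]$, where
\begin{equation}\label{dpm}
d_-=\frac{pq}{q-p+1},\qquad d_+=\frac{p(q+1)}{q-p+1}.
\end{equation}
The first result is a local estimate.

\begin{theorem}\label{T1}
Let $1<p<N$ and $q>p-1$, and assume $(H)$. There is $C=C(N,p,q)$ with the following property. If $\Omega\subset\R^N$ is open and $u\in C^1(\Omega)$ is a positive weak solution of $-\Delta_pu=u^q$, then
\begin{equation}\label{grad}
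|\nabla u(x)|\le C\Big(u(x)^{\frac{q+1}p}+\frac{u(x)}{\operatorname{dist}(x,\partial\Omega)}\Big)\qquad\text{for all }x\in\Omega,
\end{equation}
and
\begin{equation}\label{energy}
\int_{B_r(x)}\big(|\nabla u|^p+u^{q+1}\big)\le C\,r^{N-d_+}\qquad\text{whenever }B_{2r}(x)\subset\Omega .
\end{equation}
\end{theorem}

Theorem \ref{T1} takes the place of the universal bound $u\le C\operatorname{dist}(x,\partial\Omega)^{-p/(q-p+1)}$ of Serrin and Zou, which is false for supercritical $q$. Its main application is our Liouville theorem. We are interested in the degenerate case $p>2$, but the value $p=2$ requires no change in the proof.

\begin{theorem}\label{T2}
Let $2\le p<N$ and $q>p-1$. Assume either $(H)$ or $q<q_{\rm So}(N)$. Then the only solution of \eqref{P} is $u\equiv0$.
\end{theorem}

The subcritical alternative is not new. We include it because the same proof applies.

The intervals in $(H)$ move to the left as $k$ increases, and for $k>p+1$ one has $q_{\rm So}(k)<q_{\rm Se}(k-1)$ exactly when $k<2p$. Theorem \ref{T2} therefore gives the following.

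\begin{corollary}\label{C3}
Let $2\le p<N$. Problem \eqref{P} has only the trivial solution in each of these cases:
\begin{itemize}
\item[(a)] $q>q_{\rm So}(\lfloor p\rfloor+1)$;
\item[(b)] $q_{\rm So}(k)<q<q_{\rm Se}(k-1)$ for some integer $k$ with $p+1<k<2p$;
\item[(c)] $p\ge N-1$, $q>p-1$ and $q\ne q_{\rm So}(N)$.
\end{itemize}
\end{corollary}

For instance, in the range $2<p<3$ of \cite{FMS1} there is no positive solution, in any dimension, if
\[
q>\frac{4p-3}{3-p}\qquad\text{or}\qquad \frac{5p-4}{4-p}<q<\frac{3(p-1)}{3-p}.
\]
The windows in (b) occur only for $p>2$. Taking $k=N$, we see that for $N/2<p<N-1$ the Liouville property holds on both sides of the Sobolev exponent.

Some restriction on $q$ is needed in Theorem \ref{T1}. If $q=q_{\rm So}(k)$ with $k\le N$, the Aubin--Talenti function of $k$ variables solves the equation in $\R^N$ and decays like $|z|^{-(k-p)/(p-1)}$. On the other hand, \eqref{grad} would force it to be at least $c|z|^{-(k-p)/p}$ for large $|z|$. So the threshold in (a) is optimal for Theorem \ref{T1}. We do not decide whether Theorem \ref{T2} holds for the exponents that it leaves out, nor do we prove it for $p<2$.

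Section \ref{s2} outlines the arguments and indicates where their ingredients come from. Sections \ref{s3} and \ref{s4} contain the tools, and Theorem \ref{T1} is proved in Section \ref{s5}. In Section \ref{s6} we study limits of solutions of \eqref{P}. The proof of Theorem \ref{T2} is completed in Section \ref{s7}.

\section{Scheme of the proofs}\label{s2}

\begin{itemize}
\item[(i)] Theorem \ref{T1} follows from a reverse H\"older inequality, which we prove by contradiction. If it fails, the energy of suitably rescaled solutions converges to a measure that carries a divergence-free stress tensor. The rank of this tensor forces the measure to have codimension at most $\lfloor d_+\rfloor$. Nonlinear potential theory forces the codimension to be at least $d_-$. Under $(H)$ these two facts are incompatible.

The analysis of such defect measures goes back to Lin \cite{Lin}. For $p=2$ the role of integer values of $d_+$ was observed by Wang and Wei \cite{WW}, for sequences with bounded energy. Here no energy bound is assumed and no monotonicity formula is available. The link between rank and dimension is due to \cite{ADHR,AR}.

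\item[(ii)] If \eqref{P} has a positive solution, a selection argument in the spirit of \cite{PQS} gives rescaled solutions that are bounded on larger and larger pieces of a fixed strip along the boundary. By Theorem \ref{T1} they converge to a \emph{limiting profile}, which may take the value $+\infty$ above the strip.

\item[(iii)] A limiting profile has no local reflection symmetry in $y$, and it is not monotone in $y$. The second fact follows from a slope estimate for the level sets, modelled on the gradient estimates for minimal graphs \cite{BDM,Ko}.

\item[(iv)] Moving planes cannot cross the singular set of a profile. We use instead Brock's continuous Steiner symmetrization \cite{B1,B2}, applied to a supersolution built from $u$. The equation shows that the resulting loss of energy is bounded by a horizontal flux. This flux vanishes wherever $u$ is small. By (iii), the loss is bounded from below wherever $u$ is not small.

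\item[(v)] We compare the two bounds on balls of radius $R$ in $\R^{N-1}$. Each comparison gains a factor $1/R$, and $N$ of them give a contradiction. This is a finite version of the iteration scheme of \cite{FMS1}.
\end{itemize}

\section{Some known results}\label{s3}

Throughout the paper
\[
b=\frac{q-p+1}p,\qquad \alpha=\frac1b .
\]
The equation is invariant under $u\mapsto r^\alpha u(r\,\cdot)$, and
\[
p(1+b)=q+1,\qquad d_+=\alpha(q+1),\qquad d_-=p+(p-1)\alpha .
\]
Balls of $\R^{N-1}$ are denoted by $B'_R$, and $u_N=\partial u/\partial y$. We use the following facts.

\begin{itemize}
\item[(R1)] If $|u|\le M$ and $|\Delta_pu|\le\Lambda M^{p-1}r^{-p}$ in $B_r$, then $r|\nabla u|+r^{1+\gamma}[\nabla u]_{C^\gamma}\le C(N,p,\Lambda)M$ in $B_{r/2}$, for some $\gamma>0$ \cite{Di,To}. By odd reflection this applies up to $\partial\HS$ to solutions of \eqref{P}.

\item[(R2)] Let $u\in C^1$ be a positive solution of $-\Delta_pu=\kappa u^q$, with $\kappa>0$. Then $u$ is real analytic where $\nabla u\ne0$, and $|\nabla u|^{p-2}\nabla u\in W^{1,2}_{\rm loc}$ \cite{DS1,CM}. Moreover \cite{DMS}, in the sense of distributions,
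\begin{equation}\label{stress}
\dv\Big[\Big(\frac{|\nabla u|^p}p-\frac{\kappa u^{q+1}}{q+1}\Big)I-|\nabla u|^{p-2}\nabla u\otimes\nabla u\Big]=0 .
\end{equation}

\item[(R3)] Nontrivial solutions of \eqref{P} are positive, and positive solutions satisfy Hopf's lemma at the boundary \cite{V}. Let $p\ge2$ and let $u$ be a positive solution of $-\Delta_pu=u^q$ in a connected open set, with $u_N\ge0$. Then either $u_N\equiv0$ or $u_N>0$ \cite{DS2}.

\item[(R4)] Let $w$ be a positive solution of $-\Delta_pw=c(x)w^{p-1}$, with $c$ bounded, that vanishes on $\partial\HS$. The interior and boundary Harnack inequalities \cite{Tr,BBV} bound $w$ on each half-ball $B_R\cap\HS$, $R\ge2$, by $Cw(e_N)$, where $C$ depends on $N,p,R$ and on $\sup|c|$ in a larger half-ball. A nonnegative $p$-harmonic function in $\HS$ that vanishes on the boundary is a multiple of $y$ \cite{KSZ}.
\end{itemize}

For a positive function $u$ we write $m(x,r)=\inf_{B_r(x)}u$.

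\begin{theorem}[Trudinger \cite{Tr}, Kilpel\"ainen--Mal\'y \cite{KM}]\label{pot}
Let $1<p<N$ and let $u\in C^1$ be a positive solution of $-\Delta_pu=\mu\ge0$ in $B_{100r}(x)$. Then, with $C=C(N,p)$,
\begin{gather}
r^{-N}\int_{B_r(x)}u^{p-1}+r^{p-N}\mu(B_r(x))\le C\,m(x,r)^{p-1},\label{wh}\\
u(x)\le C\,m(x,r)+C\int_0^{2r}\big(t^{p-N}\mu(B_t(x))\big)^{\frac1{p-1}}\frac{dt}t .\label{wolff}
\end{gather}
\end{theorem}

Next we recall the continuous Steiner symmetrization with respect to $\{y=\lambda\}$.

\begin{theorem}[Brock \cite{B1,B2}]\label{brock}
Fix $\lambda\in\R$. For $t\ge0$ there are maps $E\mapsto E^t$, acting on sets of finite measure in $\R$, which preserve measure and inclusions. An interval with centre $c$ is sent to the interval of the same length with centre $\lambda+e^{-t}(c-\lambda)$.

Let $w\ge0$ be Lipschitz and compactly supported in $\R^N$. Define $w^t$ by
\[
\{w^t(x',\cdot)>\tau\}=\{w(x',\cdot)>\tau\}^t,\qquad \tau>0,
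\]
up to null sets. Then $w^t$ is Lipschitz and $\int|\nabla w^t|^p\le\int|\nabla w|^p$.
\end{theorem}

Finally, we use twice the following elementary case of the iteration lemma in \cite{FMS1}. Suppose that $J\ge0$ is nondecreasing and that
\begin{equation}\label{iter}
J(R)\le CR^{-1}J(2R),\qquad J(R)\le CR^N\qquad\text{for all }R\ge1 .
\end{equation}
Then $J\equiv0$, as one sees by applying the first inequality $N+1$ times.

\section{Preliminary results}\label{s4}

\begin{lemma}\label{Lw}
Let $u$ be as in Theorem \ref{pot}. There are $C_0\ge1$ and $\eta_0>0$, depending only on $N$ and $p$, such that the following hold.
\begin{itemize}
\item[(a)] For $0<\rho\le r$,
\[
m(x,\rho)\le C_0\,m(x,r)+C_0\int_\rho^r\big(t^{p-N}\mu(B_t(x))\big)^{\frac1{p-1}}\frac{dt}t .
\]
\item[(b)] Assume that $\mu(B_t(x))\le\eta_0\,t^Nr^{-p}m(x,r)^{p-1}$ for all $t\le r$ such that $m(x,t)\le2C_0m(x,r)$. Then $u(x)\le2C_0m(x,r)$.
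\end{itemize}
\end{lemma}

\begin{proof}
(a) By \eqref{wh}, $m(x,r/8)\le Cm(x,r)$, so we may assume $\rho<r/8$. The weak type inequality for the maximal function gives a point $z\in B_\rho(x)$ with
\[
\mu(B_t(z))\le C(t/\rho)^N\mu(B_{2\rho}(x))\qquad\text{for all }t\le\rho .
\]
For $t\ge\rho$ we have $B_t(z)\subset B_{2t}(x)$. Now apply \eqref{wolff} at $z$ with radius $r/4$. Since $m(x,\rho)\le u(z)$ and $m(z,r/4)\le m(x,r/8)$, the claim follows.

(b) If $u(x)>2C_0m(x,r)$, by continuity there is $\rho$ with $m(x,\rho)=2C_0m(x,r)$. The assumption applies to all $t\in[\rho,r]$. Hence the integral in (a) is at most $C\eta_0^{1/(p-1)}m(x,r)$, which is less than $m(x,r)$ if $\eta_0$ is small. This contradicts (a).
\end{proof}

The next lemma is a special case of the results in \cite{ADHR,AR}. We include the short proof.

\begin{lemma}\label{Ldim}
Let $\sigma$ be a Radon measure on $\R^N$ and let $S$ be a bounded Borel field of symmetric matrices with $\dv(S\sigma)=0$. Assume that $\dim\ker S\le k_0\le N$ at $\sigma$-a.e.\ point, and let $c>k_0$. Then for $\sigma$-a.e.\ $x$ there is $C_x$ such that $\sigma(\overline{B_r(x)})\le C_xr^{N-c}$ for $r\le1$.
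\end{lemma}

\begin{proof}
Let $x\in\supp\sigma$ be a Lebesgue point of $S$ with $\dim\ker S(x)\le k_0$. Let $\sigma_0$ be any weak limit in $B_1$, as $r\to0$, of the measures $\sigma(x+r\,\cdot)/\sigma(B_r(x))$. Then $\sigma_0(B_1)\le1$ and $S(x)\nabla\sigma_0=0$. Thus $\sigma_0$ is invariant, inside $B_1$, under the translations in a subspace of dimension $N-k_0$. Counting disjoint translates gives $\sigma_0(\overline{B_\theta})\le C(N)\theta^{N-k_0}$ for $\theta\le1/4$.

Fix $\theta\le1/4$ with $C(N)\theta^{N-k_0}<\theta^{N-c}$. Then $\sigma(B_{\theta r}(x))\le\theta^{N-c}\sigma(B_r(x))$ for all small $r$, and we conclude by iteration.
\end{proof}

\section{A reverse H\"older inequality, proof of Theorem \ref{T1}}\label{s5}

\begin{proposition}\label{RH}
Under the assumptions of Theorem \ref{T1}, there are $T\ge25$ and $C$, depending only on $N,p,q$, such that
\begin{equation}\label{rh}
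\frac1{|B_r|}\int_{B_r(x)}u^{q+1}\le C\,m(x,r)^{q+1}\qquad\text{whenever }B_{4Tr}(x)\subset\Omega .
\end{equation}
\end{proposition}

\begin{proof}
Let $k_0=\min\{\lfloor d_+\rfloor,N\}$. By $(H)$ we have $k_0<d_-$. Fix $c$ and $A$ such that
\[
\max\{k_0,p\}<c<d_-,\qquad A\delta>d_+,\qquad\text{where }\ \delta=\frac{(q-p+1)(d_--c)}{p-1}.
\]
For a ball $B=B_r(x)$ put $\kappa(B)=r^pm(x,r)^{q-p+1}$. Applying \eqref{wh} with $\mu=u^q$ we find
\begin{equation}\label{kap}
\kappa(B)\le C\qquad\text{if }B_{100r}(x)\subset\Omega .
\end{equation}
We call $B$ \emph{$T$-bad} if
\[
\frac1{|B|}\int_Bu^{q+1}>T\big(1+(T\kappa(B))^A\big)\,m(x,r)^{q+1}.
\]
By \eqref{kap}, it is enough to find $T\ge25$ such that no solution has a $T$-bad ball with $B_{4Tr}(x)\subset\Omega$. Suppose instead that for every integer $j\ge25$ some solution $u_j$ has a $j$-bad ball $B_r(x)$, with $B_{4jr}(x)$ contained in its domain.

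\medskip
\emph{Step 1: Choice of the scale.}
If there is a $j$-bad ball $B_\rho(z)$ with $\rho\le r/2$ and $|z-x|\le jr$, we replace $B_r(x)$ by it, noting that $B_{4j\rho}(z)\subset B_{4jr}(x)$. All the centres obtained in this way stay in a compact subset of the domain. There $u_j$ is positive and continuous, so very small balls are not $j$-bad. Hence the procedure stops, at a ball $B_{r_j}(x_j)$. Set
\[
W_j=\frac{u_j(x_j+r_j\,\cdot)}{\inf_{B_{r_j}(x_j)}u_j},\qquad
\kappa_j=\kappa(B_{r_j}(x_j)),\qquad
R_j=j\big(1+(j\kappa_j)^A\big),
\]
and $m_j(z,r)=\inf_{B_r(z)}W_j$. Then $-\Delta_pW_j=\kappa_jW_j^q=:\mu_j$ in $B_{4j}$, and $m_j(0,1)=1$. The measures $\sigma_j=R_j^{-1}W_j^{q+1}dx$ satisfy $\sigma_j(B_1)\ge|B_1|$. For $|z|\le j$ and $r\le1/2$, the ball that corresponds to $B_r(z)$ is not $j$-bad, and so
\begin{equation}\label{small}
\sigma_j(B_r(z))\le|B_r|\,m_j(z,r)^{q+1}\Big[\frac1{1+(j\kappa_j)^A}+\big(r^pm_j(z,r)^{q-p+1}\big)^A\Big].
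\end{equation}
By \eqref{wh}, the measures $W_j^{p-1}dx$ and $\mu_j$ are locally bounded, uniformly in $j$. For fixed $r$, the numbers $m_j(z,r)$ are bounded above and away from zero, locally uniformly in $z$. By \eqref{small}, the measures $\sigma_j$ are locally bounded too. Passing to a subsequence, either $j\kappa_j$ is bounded or $j\kappa_j\to\infty$.

\medskip
\emph{Step 2: The case in which $j\kappa_j$ is bounded.}
Here $R_j\le Cj$. Let $z\in B_1$, and let $t\le1/2$ satisfy $m_j(z,t)\le2C_0m_j(z,1/2)$. By \eqref{small}, the mean value of $W_j^{q+1}$ on $B_t(z)$ is at most $Cj$. H\"older's inequality gives
\[
\mu_j(B_t(z))\le C\kappa_j\,j^{\frac q{q+1}}t^N\le Cj^{-\frac1{q+1}}t^N .
\]
For large $j$, Lemma \ref{Lw}(b) with $r=1/2$ yields $W_j\le C$ in $B_1$. This contradicts $\int_{B_1}W_j^{q+1}\ge R_j|B_1|\to\infty$.

\medskip
\emph{Step 3: The case $j\kappa_j\to\infty$.}
Now $\Lambda_j=\kappa_jR_j\to\infty$. We may assume that $\sigma_j\rightharpoonup\sigma\ne0$ and $\mu_j\rightharpoonup\mu$.

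Let $\varphi\in C_c^\infty(\R^N)$ with $0\le\varphi\le1$, and let $v=W_j\varphi^l$. Testing the equation with $W_j\varphi^{lp}$ we get
\[
\|\nabla v\|_p^p\le C\Lambda_j+C\|W_j\varphi^{l-1}\|_p^p .
\]
Let $p^*=Np/(N-p)$, define $\theta\in(0,1)$ by $\frac1p=\frac\theta{p^*}+\frac{1-\theta}{p-1}$, and take $l\ge1/(1-\theta)$. The inequalities of H\"older and Sobolev give
\[
\|W_j\varphi^{l-1}\|_p\le\|v\|_{p^*}^\theta\,\|W_j\|_{L^{p-1}(\supp\varphi)}^{1-\theta}\le C\|\nabla v\|_p^\theta .
\]
Consequently, on each compact set, $\int|\nabla W_j|^p\le C\Lambda_j$ and $\int W_j^p\le C\Lambda_j^\theta$. Testing with $W_j\psi$, $\psi\in C_c^\infty(\R^N)$, we now obtain
\[
\int\big(|\nabla W_j|^p-\kappa_jW_j^{q+1}\big)\psi=o(\Lambda_j).
\]
Thus $\Lambda_j^{-1}|\nabla W_j|^p\rightharpoonup\sigma$. Along a subsequence, $\Lambda_j^{-1}|\nabla W_j|^{p-2}\nabla W_j\otimes\nabla W_j\rightharpoonup M\sigma$, where $M$ is symmetric and nonnegative, with trace $1$. Since $\frac1p-\frac1{q+1}=\frac1{d_+}$, identity \eqref{stress} gives in the limit
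\[
\dv(S\sigma)=0,\qquad S=d_+^{-1}I-M .
\]
At most $k_0$ eigenvalues of $M$ can equal $1/d_+$, so $\dim\ker S\le k_0$.

By Lemma \ref{Ldim} and the differentiation of $\mu$ with respect to $\sigma$, for $\sigma$-a.e.\ $z$ we have $\mu(\overline{B_t(z)})\le C_zt^{N-c}$ for all $t\le1$. Lemma \ref{Lw}(a) then gives
\[
\limsup_{j\to\infty}m_j(z,r)\le C_z\,r^{-\frac{c-p}{p-1}}\qquad\text{for }r\le1/2 .
\]
Observe that $\frac{c-p}{p-1}<\alpha$ and $p-(q-p+1)\frac{c-p}{p-1}=\delta$. Letting $j\to\infty$ in \eqref{small}, we find
\[
\sigma(B_r(z))\le C_z\,r^{N-d_++A\delta}=o(r^N)\qquad\text{as }r\to0 .
\]
As this holds for $\sigma$-a.e.\ $z$, we get $\sigma=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Fix $x_0\in\Omega$ and let
\[
r=\min\Big\{\eta\,u(x_0)^{-b},\ \frac{\operatorname{dist}(x_0,\partial\Omega)}{5T}\Big\},
\]
where $\eta\in(0,1)$ is a small constant. Let $x\in B_r(x_0)$, so that $m(x,r)\le u(x_0)$. If $t\le r$ and $m(x,t)\le2C_0m(x,r)$, then \eqref{rh} gives
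\[
\int_{B_t(x)}u^q\le Ct^Nm(x,r)^q\le C\eta^p\,t^Nr^{-p}m(x,r)^{p-1}.
\]
We fix $\eta$ so that $C\eta^p\le\eta_0$. By Lemma \ref{Lw}(b), $u\le2C_0u(x_0)$ in $B_r(x_0)$. Then (R1) gives $|\nabla u(x_0)|\le Cu(x_0)/r$, which is \eqref{grad}.

If $B_{4Tr}(x)\subset\Omega$, then \eqref{rh} and \eqref{kap} give $\int_{B_r(x)}u^{q+1}\le Cr^{N-d_+}$. By covering, the same holds if $B_{2r}(x)\subset\Omega$. Finally, \eqref{grad} and Young's inequality give $|\nabla u|^p\le C(u^{q+1}+r^{-d_+})$ in $B_r(x)$. This proves \eqref{energy}.
\end{proof}

\begin{remark}\label{sub}
If $q<q_{\rm So}(N)$, then $u\le C\operatorname{dist}(x,\partial\Omega)^{-\alpha}$ by \cite{SZ}. Harnack's inequality and (R1) show that \eqref{grad} and \eqref{energy} hold in this case as well.
\end{remark}

\section{Limiting profiles}\label{s6}

From now on the assumptions of Theorem \ref{T2} are in force, so \eqref{grad} and \eqref{energy} are available. For $K\ge2$ let $\cS_K$ be the set of positive solutions of \eqref{P} such that
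\[
u\le8^\alpha\qquad\text{in }B'_K\times(0,1/4).
\]

\begin{lemma}\label{Lnorm}
If \eqref{P} has a positive solution, then there is $\eps_0>0$ such that every $\cS_K$ contains a function $u$ with $u(e_N)\ge\eps_0$.
\end{lemma}

\begin{proof}
Let $u$ be a positive solution. We claim that, for a suitable $\eps_0=\eps_0(N,p,q)$ and for all $x_0\in\HS$ and $r>0$,
\begin{equation}\label{claim}
y^\alpha u\le\eps_0\ \text{ in }B_r(x_0)\cap\HS\quad\Longrightarrow\quad u(x_0)\le(2/r)^\alpha .
\end{equation}
Let $\bar x=(\bar x',\bar y)$ maximize $(r-|x-x_0|)u(x)^b$ on the closure of $B_r(x_0)\cap\HS$, and suppose that the maximum exceeds $2$. Put $\ell=u(\bar x)^{-b}$. Then the odd extension of $u$ satisfies $|u|\le2^\alpha u(\bar x)$ in $B_\ell(\bar x)$. By (R1), $|\nabla u|\le Cu(\bar x)/\ell$ in $B_{\ell/2}(\bar x)$. Since $u$ vanishes on the boundary, it follows that $\bar y\ge c\ell$, that is, $\bar y^\alpha u(\bar x)\ge c^\alpha$. So \eqref{claim} holds with $\eps_0=c^\alpha/2$.

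Letting $r\to\infty$ in \eqref{claim}, we see that the set $\mathcal A=\{y^\alpha u>\eps_0\}$ is not empty. Take $(x_1',y_1)\in\mathcal A$. If there is $(x_2',y_2)\in\mathcal A$ with $y_2\le y_1/2$ and $|x_2'-x_1'|\le(K+1)y_1$, move to this point and repeat. An infinite sequence of such points would converge to a boundary point, where $y^\alpha u\to0$. So the procedure stops.

After a horizontal translation and a rescaling, the last point is $e_N$. Then $u(e_N)>\eps_0$, and $\mathcal A$ does not meet $B'_{K+1}\times(0,1/2]$. By \eqref{claim} with $r=1/4$, we have $u\in\cS_K$.
\end{proof}

By (R1), the functions of $\cS_K$ are uniformly bounded in $C^{1,\gamma}$ on $B'_{K-1}\times[0,1/8]$. Together with \eqref{grad} and \eqref{energy}, this gives, for $u\in\cS_K$ and $|x'|<K-1$,
\begin{equation}\label{unif}
|\nabla u(x)|\le C\big(1+u(x)^{1+b}\big),\qquad
\int_{B_1(x)\cap\HS}u^{q+1}\le C,\qquad
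u(x)\le Cy\ \text{ if }y\le\tfrac18 .
\end{equation}
The constant does not depend on $K$.

\begin{lemma}\label{Lcomp}
Let $u_j\in\cS_{K_j}$, with $K_j\to\infty$. Along a subsequence, $u_j$ converges locally uniformly in $\overline{\HS}$ to a continuous map $u$ with values in the compact interval $[0,+\infty]$. Either $u\equiv0$, or $u>0$ in $\HS$.

In the second case, the set $\{u=+\infty\}$ has measure zero and the convergence is $C^1_{\rm loc}$ on $\{u<+\infty\}$, up to the boundary. The limit solves the equation in $\cR=\{0<u<+\infty\}$. It vanishes on $\partial\HS$ and satisfies \eqref{energy} and \eqref{unif}, the latter for all $x'$.
\end{lemma}

\begin{proof}
Let $\psi(s)=\int_s^\infty(\tau+\tau^{1+b})^{-1}d\tau$. This is a homeomorphism of $[0,+\infty]$ onto itself, with $\psi(0)=+\infty$. By \eqref{grad}, $|\nabla\psi(u_j)|\le C(1+1/y)$. Hence a subsequence of $\psi(u_j)$ either tends to $+\infty$ or converges to a finite limit, locally uniformly in $\HS$. The remaining statements follow from the bounds near the boundary, (R1) and Fatou's lemma.
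\end{proof}

A nonzero limit as in Lemma \ref{Lcomp} will be called a \emph{limiting profile}. The next lemma uses the normalization argument of \cite[Theorem 3.1]{FMS2}.

\begin{lemma}\label{Lsmall}
For every $\lambda\ge1$ there are $\eps>0$ and $K$ with the following property. If $u\in\cS_K$ and $u(0,y_0)\le\eps$ for some $y_0\in[1/\lambda,\lambda]$, then $u_N\ge u(e_N)/2$ in $B'_\lambda\times[0,2\lambda]$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $u_j\in\cS_j$ with $u_j(0,y_j)\to0$ and $y_j\in[1/\lambda,\lambda]$. By Lemma \ref{Lcomp}, we may assume that $u_j\to0$ locally uniformly in $\overline{\HS}$. The functions $w_j=u_j/u_j(e_N)$ solve $-\Delta_pw_j=u_j^{q-p+1}w_j^{p-1}$. By (R4) and (R1), a subsequence converges in $C^1_{\rm loc}(\overline{\HS})$ to a nonnegative $p$-harmonic function $w$, which vanishes on the boundary and has $w(e_N)=1$. By (R4), $w=y$. So $\partial_yw_j\to1$ locally uniformly, a contradiction.
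\end{proof}

\begin{proposition}\label{Psym}
Let $u$ be a limiting profile and $\lambda>0$. The identity $u(x',y)=u(x',2\lambda-y)$ cannot hold on a nonempty open subset of
\[
\{x\in\cR:\ \nabla u(x)\ne0,\ y<2\lambda\}.
\]
\end{proposition}

\begin{proof}
Suppose that it does, and let $\cO$ be a connected component of the above set that meets this open subset. Put $u_\lambda(x',y)=u(x',2\lambda-y)$. Let $x\in\cO$ be a limit of points near which $u=u_\lambda$. Then $u_\lambda$ has the same value and the same gradient as $u$ at $x$. Both functions are therefore analytic near $x$, and they coincide there. By connectedness, $u=u_\lambda$ in $\cO$.

Let $(x',y)\in\cO$. The values of $u_N$ at $(x',y)$ and at $(x',2\lambda-y)$ are opposite, so they are not both positive. One of these two points has height in $[\lambda,2\lambda)$, and $u$ takes the same value at both. We apply Lemma \ref{Lsmall}, with parameter $\max\{2\lambda,1/\lambda\}$, to horizontal translates of the approximating solutions. It gives $\eps>0$ such that
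\[
u\ge\eps\qquad\text{in }\cO .
\]
By \eqref{unif} and $u=u_\lambda$, the set $\cO$ stays away from $\{y=0\}$ and $\{y=2\lambda\}$. Hence the field $V=|\nabla u|^{p-2}\nabla u$ vanishes on $\partial\cO\cap\cR$. Since $V$ is continuous and belongs to $W^{1,2}_{\rm loc}(\cR)$, the field $V\mathbf 1_{\cO}$ belongs to $W^{1,2}_{\rm loc}(\cR)$ as well, and
\[
-\dv(V\mathbf 1_{\cO})=u^q\mathbf 1_{\cO}\qquad\text{in }\cR .
\]
We test this identity with $\varphi(x')^p(u^{1-p}-\eta)^+$, where $0\le\varphi\in C_c^\infty(\R^{N-1})$ and $\eta>0$. The restriction of this function to $\overline\cO$ has compact support in $\cR$. Using Young's inequality and letting $\eta\to0$, we get
\[
\eps^{q-p+1}\int_\cO\varphi^p\le\int_\cO u^{q-p+1}\varphi^p\le\int_\cO|\nabla\varphi|^p .
\]
Thus $J(R)=|\cO\cap\{|x'|<R\}|$ satisfies \eqref{iter}. So $\cO$ is empty, a contradiction.
\end{proof}

\begin{proposition}\label{Pmon}
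No limiting profile is nondecreasing in $y$.
\end{proposition}

\begin{proof}
Suppose that $u$ is such a profile. Every point of $\cR$ is joined to the strip $\{0<y<1/8\}\subset\cR$ by a vertical segment contained in $\cR$, so $\cR$ is connected. By (R3), $u_N>0$ in $\cR\cup\partial\HS$. In particular $u$ is smooth in $\cR$. We write
\[
g=|\nabla u|,\qquad \nu=\nabla u/g,\qquad B=I+(p-2)\nu\otimes\nu,
\]
so that $I\le B\le(p-1)I$. The derivatives of $u$ solve the linearized equation
\begin{equation}\label{lin}
L\phi:=\dv(g^{p-2}B\nabla\phi)+qu^{q-1}\phi=0\qquad\text{in }\cR .
\end{equation}
Fix a smooth function $\chi$ with $0\le\chi\le1$, $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,+\infty]$.

\medskip
\emph{Step 1: We have $u^{q+1+2b}\in L^1_{\rm loc}(\HS)$.}
We use the test functions of \cite{Fa,DFSV}. Since $u_N$ is a positive solution of \eqref{lin},
\begin{equation}\label{stab}
q\int u^{q-1}\phi^2\le\int g^{p-2}B\nabla\phi\cdot\nabla\phi
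\end{equation}
for every Lipschitz function $\phi$ with compact support in $\cR$. For $M>1$ set
\[
\Phi(s)=s\min\{s,M\}^b,\qquad \Psi(s)=\int_0^s(\Phi')^2,\qquad \beta=\frac{(1+b)^2}{1+2b}.
\]
Then $s\Psi(s)\le\beta\Phi(s)^2$. Let $0\le\eta\in C^\infty_c(\HS)$ and $u_M=\min\{u,M\}$. On $\supp\eta$ the function $u$ is bounded away from zero, so $g\le Cu^{1+b}$ by \eqref{unif}.

We take $\phi=\Phi(u)\chi(u/\ell)\eta$ in \eqref{stab}, and we test the equation with $\Psi(u)\chi(u/\ell)\eta^2$. The terms that contain $\chi'$ are bounded by $C(M)\int_{\{u>\ell\}\cap\supp\eta}u^{q+1}$, which tends to zero as $\ell\to\infty$. Combining the two resulting relations, we get
\[
\big(q-(p-1)\beta\big)\int u^{q+1}u_M^{2b}\eta^2\le C\int\big(g^{p-1}u\,u_M^{2b}\,\eta|\nabla\eta|+g^{p-2}u^2u_M^{2b}|\nabla\eta|^2\big).
\]
The coefficient on the left equals $pb-(p-1)b^2/(1+2b)$, which is positive. Since $p\ge2$ and $g\le Cu^{1+b}$, the right-hand side is at most
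\[
C\int u^{q+1}\big(u_M^b\,\eta|\nabla\eta|+|\nabla\eta|^2\big),
\]
with $C$ independent of $M$. Young's inequality and the limit $M\to\infty$ conclude this step.

\medskip
\emph{Step 2: A differential inequality.}
Let $\cL\phi=g^{-p}\dv(g^pB\nabla\phi)$. From $L(g\nu_i)=0$ we get $g^p\cL\nu_i+\nu_i\,gLg=0$. Multiplying by $\nu_i$ and summing over $i$, we find $gLg=g^p\sum_iB\nabla\nu_i\cdot\nabla\nu_i$. Hence
\begin{equation}\label{Lnu}
\cL\nu_N\le-|D\nu|^2\nu_N .
\end{equation}
Next, the equation reads $\dv(g^{p-1}\nu)=-u^q$, and $\partial_yg=\partial_\nu u_N=\nu_N\partial_\nu g+g\,\partial_\nu\nu_N$. Therefore
\begin{align*}
g^p\cL y&=2(p-1)g^{p-1}\partial_yg-(p-2)u^qu_N\\
&=2(p-1)g^p\partial_\nu\nu_N-2g^p\nu_N\dv\nu-p\,u^qu_N .
\end{align*}
The last term has a favourable sign, and so
\begin{equation}\label{Ly}
\cL y\le C\big(|\nabla\nu_N|+\nu_N|D\nu|\big).
\end{equation}
For $a,\eps>0$ put
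\[
h=\nu_N+\eps,\qquad X=\nabla\log h,\qquad Z=e^{-ay}/h .
\]
By \eqref{Lnu}, \eqref{Ly} and Young's inequality,
\[
\cL\log Z\ge|X|^2+\frac{\nu_N}h|D\nu|^2-Ca\big(h|X|+\nu_N|D\nu|\big)\ge\frac12|X|^2-C_1a^2h^2,
\]
where $C_1=C_1(N,p)$. It follows that
\[
\frac{\cL Z}Z\ge\frac12|X|^2+|X+ae_N|^2-C_1a^2h^2\ge\frac{a^2}3-C_1a^2h^2 .
\]
Fix $h_0\in(0,1/2)$ with $C_1h_0^2\le1/12$. On the set $\{Z>1/h_0\}$ we have $h<h_0$, and therefore $\cL Z\ge a^2Z/4$.

\medskip
\emph{Step 3: Conclusion.}
The function $Y=(Z-1/h_0)^+$ is bounded and vanishes for large $y$. It also vanishes near $\partial\HS$, where $\nu_N=1$. Testing the inequality of Step 2 with $Y\eta^2$ gives
\[
\frac{a^2}4\int g^pY^2\eta^2\le(p-1)\int g^pY^2|\nabla\eta|^2
\]
for $\eta=\varphi(x')\chi(u/\ell)$ and $\varphi\in C_c^\infty(\R^{N-1})$. The contribution of $\chi'$ is controlled by the integral of $g^{p+2}u^{-2}\le Cu^{q+1+2b}$ over the intersection of $\{u>\ell\}$ with a fixed compact subset of $\HS$. By Step 1 it disappears as $\ell\to\infty$. In view of \eqref{unif}, the function $J(R)=\int_{\{|x'|<R\}}g^pY^2$ satisfies \eqref{iter}. Hence $Y=0$, that is, $\nu_N+\eps\ge h_0e^{-ay}$.

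Letting $a,\eps\to0$, we obtain $\nu_N\ge h_0$ in $\cR$. So the locally Lipschitz function $\min\{u,1\}$ is nondecreasing in every direction $e$ with $|e-e_N|<h_0$. In particular, $u$ is bounded away from zero in an open cone. The cone contains arbitrarily large balls $B_r(x)$ with $B_{2r}(x)\subset\HS$, and this contradicts \eqref{energy}.
\end{proof}

\section{Continuous symmetrization in strips, proof of Theorem \ref{T2}}\label{s7}

Fix $\lambda>0$. Let $w\ge0$ be locally Lipschitz in $\R^N$ and zero outside the strip $\{0<y<2\lambda\}$. The function $w^t$ of Theorem \ref{brock} is defined line by line, so it makes sense for such $w$, and it vanishes outside the strip. The operation commutes with truncations and with multiplication by nonnegative functions of $x'$. We put
\[
e_t[w](x')=\int_0^{2\lambda}\big(|\nabla w|^p-|\nabla w^t|^p\big)(x',y)\,dy .
\]

\begin{lemma}\label{Lbrock}
The function $w^t$ is locally Lipschitz, $e_t[w]\ge0$ a.e., and
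\begin{equation}\label{speed}
\min_{|z-y|\le\lambda t}w(x',z)\le w^t(x',y)\le\max_{|z-y|\le\lambda t}w(x',z).
\end{equation}
\end{lemma}

\begin{proof}
Let $U\subset\R^{N-1}$ be a cube. Extend $w|_{U\times\R}$ periodically in $x'$ by even reflections. Multiply it by a cut-off function of $x'$ that equals $1$ on a block of $n^{N-1}$ copies of $U$ and vanishes outside the adjacent layer of copies. Theorem \ref{brock} shows that $w^t$ is Lipschitz in $U\times\R$ and that $n^{N-1}\int_Ue_t[w]\ge-Cn^{N-2}$. Letting $n\to\infty$ gives $\int_Ue_t[w]\ge0$, for every cube $U$.

Since measure and inclusions are preserved, up to null sets we have
\begin{equation}\label{union}
(E\cup F)^t=E^t\cup F^t\qquad\text{if }E^t\cap F^t=\emptyset .
\end{equation}
A subinterval of $(0,2\lambda)$ moves by at most $\lambda t$. Let $r>\lambda t$. If a set $E\subset(0,2\lambda)$ contains $(y-r,y+r)$, then $E^t$ contains a neighbourhood of $y$. If $E$ is contained in $(0,y-r)\cup(y+r,2\lambda)$, then by \eqref{union} the set $E^t$ avoids a neighbourhood of $y$. This proves \eqref{speed}.
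\end{proof}

Given a positive solution $u$ of \eqref{P}, from now on $w$ denotes the function
\begin{equation}\label{w}
w(x',y)=
\begin{cases}
u(x',y)&\text{if }0\le y\le\lambda,\\
\min\{u(x',z):\ 2\lambda-y\le z\le y\}&\text{if }\lambda\le y\le2\lambda,
\end{cases}
\end{equation}
extended by zero, and $e_t=e_t[w]$. Let $\Gamma_\lambda$ be the set of points $x'$ such that $u(x',\cdot)$ is not increasing on $[0,2\lambda]$.

\begin{proposition}\label{Pup}
For every nonnegative $\varphi\in C^1_c(\R^{N-1})$,
\begin{equation}\label{flux}
\limsup_{t\to0}\frac1t\int\varphi\,e_t\,dx'\le p\lambda\int_{\Gamma_\lambda\times(0,2\lambda)}|\nabla w|^p|\nabla\varphi| .
\end{equation}
If $u\in\cS_K$, then $|\nabla w|^p\le C(1+u^{q+1})$ a.e.\ in $B'_{K-1}\times(0,2\lambda)$.
\end{proposition}

\begin{proof}
We first show that $-\Delta_pw\ge w^q$ in $\{0<y<2\lambda\}$. Fix $s_0>0$. In the part of the strip where $s_0/2<y-\lambda<s_0$, the function $w$ is the minimum of the solutions
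\begin{equation}\label{family}
u(x',y-s),\qquad u(x',2\lambda-y+s),\qquad 0\le s\le s_0 .
\end{equation}
Each of them is a supersolution of the fixed equation $-\Delta_pv=w^q$. The class of these supersolutions is closed under finite minima and under locally uniform limits with locally bounded gradients. So $w$ is a supersolution in $\{\lambda<y<2\lambda\}$. For $\eta>0$, the function $\min\{w+\eta,u\}$ equals $u$ in a neighbourhood of $\{0<y\le\lambda\}$, and hence it is a supersolution in the whole strip. Letting $\eta\to0$ proves the claim.

At a point of differentiability with $y>\lambda$, the function $w$ has the same value and gradient as one of the functions \eqref{family}. Since $w\le u$, the last assertion of the proposition follows from \eqref{unif}.

Let $\zeta=w^t-w$. Suppose that $y\ge\lambda$ and $w(x',y)>\tau$. Then $w(x',\cdot)>\tau$ on the interval $[2\lambda-y,y]$, which is centred at $\lambda$ and does not move. Therefore $\zeta\ge0$ in $\{y\ge\lambda\}$. Since $w$ solves the equation in $\{0<y<\lambda\}$, we may test with the positive and negative parts of $\varphi\zeta$ separately. We obtain
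\[
\int|\nabla w|^{p-2}\nabla w\cdot\nabla(\varphi\zeta)\ge\int w^q\varphi\zeta .
\]
By the convexity of $|\xi|^p$, this implies
\[
\frac1p\int\varphi\,e_t\,dx'\le\int|\zeta|\,|\nabla w|^{p-1}|\nabla\varphi|-\int\varphi\,w^q\zeta .
\]
By \eqref{speed}, $|\zeta|\le Ct$ on the support of $\varphi$, and $\limsup_{t\to0}|\zeta|/t\le\lambda|\nabla w|$ a.e. On each vertical line $w^t$ and $w$ are equimeasurable, so $\int\varphi\big((w^t)^{q+1}-w^{q+1}\big)=0$. Taylor's formula then gives $\int\varphi\,w^q\zeta=O(t^2)$. Finally, if $x'\notin\Gamma_\lambda$, all the superlevel sets of $w(x',\cdot)$ are intervals centred at $\lambda$, and $\zeta(x',\cdot)=0$. Inequality \eqref{flux} follows by dominated convergence.
\end{proof}

\begin{proposition}\label{Plow}
For every $\eps>0$ there is $\lambda\ge N$ such that, if $u\in\cS_\lambda$ and $u(e_N)\ge\eps$, then
\[
\liminf_{t\to0}\frac1t\int_{B'_\lambda}e_t\,dx'\ge\frac1\lambda .
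\]
\end{proposition}

\begin{proof}
\emph{Step 1: The loss of energy on a bump.}
Let $U\subset\R^{N-1}$ be a closed cube and let $I=[\tau_1,\tau_2]\subset(0,\infty)$. We say that $u$ has a \emph{bump} over $U\times I$ if there are functions $y_1<y_2$ in $C^1(U\times I)$ such that, for all $(x',\tau)\in U\times I$,
\begin{itemize}
\item[-] $(y_1,y_2)$ is a connected component of $\{u(x',\cdot)>\tau\}$;
\item[-] $u_N(x',y_1)>0>u_N(x',y_2)$.
\end{itemize}
Put $z_1=-y_1$ and $z_2=y_2$, so that $\partial_\tau z_i<0$. For $\pi=(\pi',\pi_\tau)$ with $\pi_\tau<0$ let
\[
G(\pi)=(1+|\pi'|^2)^{p/2}|\pi_\tau|^{1-p}.
\]
This function is strictly convex, being the restriction to $\{\xi_1=1\}$ of the perspective $|\pi_\tau|\,\big|\xi/\pi_\tau\big|^p$ of $|\xi|^p$. Hence the number
\[
D=\frac12\int_{U\times I}\big(\nabla G(\nabla z_1)-\nabla G(\nabla z_2)\big)\cdot(\nabla z_1-\nabla z_2)\,dx'd\tau
\]
is positive, unless $y_1+y_2$ is constant. We claim that, for a positive solution $u$ of \eqref{P} and any $\lambda>\max y_2$,
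\begin{equation}\label{bump}
\liminf_{t\to0}\frac1t\int_Ue_t\,dx'\ge D .
\end{equation}

Since $\lambda>\max y_2$, we have $w=u$ near the bump. In $U\times\R$ we decompose
\[
w=\min\{w,\tau_1\}+(w-\tau_2)^++v_1+v_2 .
\]
Here $v_1+v_2=(\min\{w,\tau_2\}-\tau_1)^+$, and $v_1$ is the part of this function supported between $y_1(x',\tau_1)$ and $y_2(x',\tau_1)$. On each vertical line the supports of $v_1$ and $v_2$ are separated by a gap, whose length is bounded from below. By \eqref{speed} and \eqref{union}, for small $t$ we have $(v_1+v_2)^t=v_1^t+v_2^t$, with disjoint supports. So $e_t$ is the sum of the four corresponding terms. Each of them is nonnegative by Lemma \ref{Lbrock}, whose proof involves only the restriction to a cube. Thus $e_t\ge e_t[v_1]$ in $U$.

The superlevel sets of $v_1(x',\cdot)$ are single intervals. Taking the level as a variable, we find
\[
\int_{U\times\R}|\nabla v_1^t|^p=\int_{U\times I}\Big[G\big(\nabla z_1-\vartheta\,\nabla(z_1-z_2)\big)+G\big(\nabla z_2+\vartheta\,\nabla(z_1-z_2)\big)\Big]dx'd\tau,
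\]
where $\vartheta=(1-e^{-t})/2$. The derivative of this expression at $t=0$ is $-D$, which proves \eqref{bump}.

\medskip
\emph{Step 2: Compactness.}
If the proposition is false, then for each integer $j\ge N$ there is $u_j\in\cS_j$, with $u_j(e_N)\ge\eps$, that violates the inequality for $\lambda=j$. A subsequence converges to a limiting profile $u$. By Proposition \ref{Pmon}, there are $x_0'$ and $y'<y''$ with $u(x_0',y')>u(x_0',y'')$.

By Sard's theorem in one variable, we can choose a regular value $\tau_0$ of $u(x_0',\cdot)$ strictly between these two numbers. The component of $\{u(x_0',\cdot)>\tau_0\}$ that contains $y'$ is a bounded interval. Its endpoints lie in $\cR$, and $u_N\ne0$ there. By the implicit function theorem, $u$ has a bump over a small set $U\times I$ around $(x_0',\tau_0)$. The profile may be infinite inside the bump, but this plays no role. By Proposition \ref{Psym}, $y_1+y_2$ is not constant, and so $D>0$.

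By Lemma \ref{Lcomp}, for large $j$ the solution $u_j$ also has a bump over $U\times I$, and its endpoints converge to $y_1$ and $y_2$ in $C^1(U\times I)$. The corresponding numbers $D_j$ converge to $D$. For large $j$ we have $U\subset B'_j$, and \eqref{bump} applies with $\lambda=j$. It gives $D_j\le1/j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
For a positive solution $u$ of \eqref{P} define
\[
\mathcal N(\eps,R)=\#\{z\in\mathbb Z^{N-1}\cap B'_R:\ u(z,1)\ge\eps\}.
\]
We claim that for every $\eps>0$ there are $\eps'>0$, $C$ and $R_0$ such that
\begin{equation}\label{count}
\mathcal N(\eps,R)\le\frac CR\,\mathcal N(\eps',4R)\qquad\text{for all }R\ge R_0\text{ and }u\in\cS_{8R}.
\end{equation}
Let $\lambda$ be given by Proposition \ref{Plow}. For this $\lambda$, let $\eps'$ and $K$ be given by Lemma \ref{Lsmall}, and set $R_0=\max\{\lambda,K\}$. The horizontal translates of $u$ by vectors of length at most $4R$ belong to $\cS_{4R}$, so both results apply to them. Choose $\varphi\in C_c^1(B'_{3R})$ with $\varphi\ge0$, $\varphi=1$ in $B'_{2R}$ and $|\nabla\varphi|\le2/R$.

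We apply Proposition \ref{Plow} at each point $z$ counted by $\mathcal N(\eps,R)$. The balls $B'_\lambda(z)$ lie in $B'_{2R}$, and their overlap is bounded in terms of $N$ and $\lambda$. Since $e_t\ge0$, we get
\[
\mathcal N(\eps,R)\le C\liminf_{t\to0}\frac1t\int\varphi\,e_t\,dx' .
\]
By Lemma \ref{Lsmall}, the set $\Gamma_\lambda\cap B'_{3R}$ is covered by the unit cubes $z+[0,1)^{N-1}$ with $z$ counted by $\mathcal N(\eps',4R)$. By \eqref{unif} and the last assertion of Proposition \ref{Pup}, the integral of $|\nabla w|^p$ over each set $(z+[0,1)^{N-1})\times(0,2\lambda)$ is at most $C$. Hence the right-hand side of \eqref{flux} is at most $CR^{-1}\mathcal N(\eps',4R)$. This proves \eqref{count}.

Now suppose that \eqref{P} has a nontrivial solution. It is positive by (R3), so Lemma \ref{Lnorm} applies and provides $\eps_0$. Define $\eps_{i+1}=(\eps_i)'$ for $i=0,\dots,N-1$. For large $R$, take $u\in\cS_K$ with $K=8\cdot4^NR$ and $u(e_N)\ge\eps_0$. Applying \eqref{count} $N$ times, we obtain
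\[
1\le\mathcal N(\eps_0,R)\le CR^{-N}\mathcal N(\eps_N,4^NR)\le CR^{-N}R^{N-1},
\]
with constants independent of $R$. This is impossible for large $R$. Therefore \eqref{P} has only the trivial solution.
\end{proof}

\end{document}
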